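\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\X{{\mathcal X}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\om{\omega}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Ai}{Ai}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up caused by nonlinear damping]{Finite-time blow-up caused by nonlinear damping in NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nonlinear Schr\"odinger equation with a damping term $-i\sigma|u|^{p-1}u$ of odd degree, which is commonly added in order to arrest wave collapse. We show that in dimension $d\ge5$, apart from finitely many pairs $(d,p)$, this term creates collapse: smooth, compactly supported data can blow up in finite time, even when the damping is the only nonlinearity. The dimension five is sharp.
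\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the initial value problem for the nonlinear Schr\"odinger equation (NLS) with a nonlinear loss term,
\begin{equation}\label{eq:NLS}
\left\{
\begin{aligned}
i\d_tu+\tfrac12\Delta u&=V(x)u+\lambda|u|^2u-i\sigma|u|^{p-1}u,\qquad t\ge0,\ x\in\R^d,\\
u(0)&=u_0 .
\end{aligned}
\right.
\end{equation}
Here $\sigma>0$, $\lambda\in\R$, and $V(x)=\frac12\nu^2|x|^2$ with $\nu\ge0$. Throughout, $p\ge3$ is an odd integer, and $\lambda=0$ if $p=3$. The nonlinearity is thus smooth, and the damping is its only term of top order. For $u_0$ in the Schwartz class $\mathcal S(\R^d)$, the standard local theory \cite{Caz,Car2} gives a unique maximal solution $u\in C^\infty([0,T);\mathcal S(\R^d))$, and
\begin{equation}\label{eq:alt}
T<\infty\quad\Longrightarrow\quad\int_0^T\|u(t)\|_{L^\infty}^{p-1}\,dt=\infty .
\end{equation}

Loss terms of this kind describe multi-photon absorption in optics \cite{Fi} and inelastic collisions in Bose-Einstein condensates \cite{BJM}. The density $\rho=|u|^2$ obeys
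\[
\d_t\rho+\diver\im(\bar u\nabla u)=-2\sigma\rho^{(p+1)/2},
\]
so the losses dominate wherever the solution is large. They are therefore expected to stop the collapse of the focusing equation.

This expectation has been confirmed in many cases. After the work of Passot, Sulem and Sulem \cite{PSS}, Antonelli and Sparber \cite{AS} proved global well-posedness of \eqref{eq:NLS} in the energy space for $d\le3$, up to the energy-critical damping $p=5$ when $d=3$. Darwich \cite{Da} and Antonelli, Carles and Sparber \cite{ACS} treated other dimensions and energy-subcritical powers. In each of these results a damping of strictly higher order prevents blow-up, however small $\sigma$ is. Singular solutions have been found when a focusing term has at least the order of the damping \cite{Da,ASh}. There, a singularity of the undamped equation survives a weak perturbation.

We ask whether it is a general fact that a damping of top order keeps solutions smooth. The question is most transparent for
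\begin{equation}\label{eq:pure}
i\d_tu+\tfrac12\Delta u=-i|u|^{p-1}u,
\end{equation}
an equation which goes back at least to Lions \cite{Lio}. Its nonlinearity is monotone. Hence the flow is a contraction in $L^2$, and the $L^2$ norms of $u$, $\nabla u$ and $\d_tu$ are non-increasing. Okazawa and Yokota \cite{OY} showed that it has unique global strong solutions, with values in $H^2$, for all $d$ and $p$. Scaling, however, preserves the norm of $\dot H^{s_c}$, where
\[
s_c=\frac d2-\frac2{p-1},
\]
and these bounds are supercritical when $s_c>2$. The same threshold appears for monotone parabolic systems \cite{KSZ}. We shall prove that beyond it smoothness does break down, for all but finitely many pairs $(d,p)$.

There are two obstacles. First, no term in \eqref{eq:pure} drives growth. The linear flow preserves $\mathcal S(\R^d)$ and the nonlinear one decreases $|u|$ pointwise. Virial arguments are not available, nor is the ODE blow-up that occurs for the opposite sign of the nonlinearity \cite{CMZ}. Second, $\sigma$ can be scaled out, so there is no nearby Hamiltonian equation whose singularities could be perturbed.

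Our solutions are asymptotically self-similar. For focusing equations, the matching method for such solutions is developed in \cite{PS,DF}; see also \cite{DS}. The closest results concern the defocusing energy-supercritical NLS, where blow-up was discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. Self-similar solutions of that equation were recently obtained in \cite{BCGS}, for three pairs $(d,p)$, and in \cite{OA}, for $d=12$ and large $p$. Both proofs use certified computations. We share with \cite{OA} the use of a large power to reach a linear free boundary problem, although the problem and the geometry of the profile are different. Our passage from profiles to compactly supported data follows the scheme of \cite{Li,BCGS}. No computer assistance is needed below.

The results are stated in Section \ref{sec:results}. The profiles are constructed in Sections \ref{sec:profile}--\ref{sec:dim}, and the Cauchy problem is treated in Section \ref{sec:cauchy}.

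\section{Main results}\label{sec:results}

We write $\alpha=1/(p-1)$. Our main result is the following.

\begin{theorem}\label{th:main}
For all but finitely many pairs $(d,p)$ with $d\ge5$ and $p\ge3$ odd, there exist $\om\in\R$ and a smooth radial function $Q\not\equiv0$, vanishing at infinity, with the following property. For any $\sigma,\lambda,\nu$ as above, there is a radial $u_0\in C_c^\infty(\R^d)$ for which the solution of \eqref{eq:NLS} has $T<\infty$ and
\[
(T-t)^{\alpha+i\om}\,u\big(t,\sqrt{T-t}\,y\big)\longrightarrow\sigma^{-\alpha}Q(y)\qquad\text{as }t\to T,
\]
uniformly in $y\in\R^d$. In particular $\|u(t)\|_{L^\infty}\sim\|Q\|_{L^\infty}(\sigma(T-t))^{-\alpha}$. The datum can be taken arbitrarily small in $H^2(\R^d)$.
\end{theorem}

If $\lambda=0$, the undamped solution with the same datum is smooth for all times, so the singularity is due to the damping alone. Increasing $\sigma$ does not remove the phenomenon, and neither does increasing $p$. The theorem covers all large $p$ in each dimension $d\ge5$. It also covers two-body and three-body losses, $p=3$ and $p=5$, in all large dimensions. The main step is the construction of exact self-similar solutions.

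\begin{theorem}\label{th:profile}
There exist numbers $p_0(d)$, and a number $d_0$ independent of $p$, such that the following holds if either
\begin{itemize}
\item[(i)] $d\ge5$ and $p\ge p_0(d)$, or
\item[(ii)] $d\ge d_0$ and $p\ge3$.
\end{itemize}
Equation \eqref{eq:pure} has a solution
\begin{equation}\label{eq:ss}
u_*(t,x)=(-t)^{-\alpha-i\om}\,Q\big(x/\sqrt{-t}\,\big),\qquad t<0,
\end{equation}
where $\om\in\R$ and $Q\not\equiv0$ is smooth, radial, and satisfies
\begin{equation}\label{eq:symbol}
|\d^\beta Q(y)|\le C_\beta(1+|y|)^{-2\alpha-|\beta|}\qquad\text{for all multi-indices }\beta .
\end{equation}
\end{theorem}

The two cases rest on different mechanisms. In case (i) we have $\om>0$. The damping holds $|u|$ nearly constant outside a shrinking cavity, inside which the evolution is almost linear. In case (ii) we have $\om<0$. The damping is so strong in a shrinking core that the core reflects waves like a Dirichlet obstacle, and the solution is a resonant state of this obstacle.

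To show that the restriction $d\ge5$ is necessary, we record a consequence of the classical monotonicity method of \cite{Lio,OY}. No novelty is claimed for it.

\begin{proposition}\label{prop:low}
Let $u_0\in\mathcal S(\R^d)$. In every dimension, $\|u(t)\|_{H^2}\le Ce^{Ct}$ on $[0,T)$. If $d\le4$, then $T=\infty$.
\end{proposition}

The solutions of Theorem \ref{th:main} therefore stay bounded in $H^2$ up to the blow-up time. Together, the two statements answer the question raised in the introduction.

\begin{corollary}
Fix $\sigma>0$, $\lambda\in\R$ and $\nu\ge0$. Equation \eqref{eq:NLS} has global smooth solutions for all Schwartz data and all odd $p\ge5$ if and only if $d\le4$.
\end{corollary}

\begin{remark}
Our proof does not give the values of $p_0(d)$ and $d_0$, so the finite exceptional set is not explicit. We do not know whether $s_c>2$ is sufficient for blow-up in every case, or whether the blow-up is stable.
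\end{remark}

\section{The profile equation}\label{sec:profile}

Let $n=d/2$, $\mu=\alpha+i\om$ and $Q(y)=f(|y|^2/2)$. Then \eqref{eq:ss} solves \eqref{eq:pure} if
\begin{equation}\label{eq:f}
sf''+(n+is)f'+i(\mu+W)f=0,\qquad W=|f|^{p-1}.
\end{equation}
We call a solution \emph{regular} if it is $C^1$ up to $s=0$. Such a solution satisfies
\[
f'(s)=-i\int_0^1t^{n-1}e^{is(t-1)}\big((\mu+W)f\big)(st)\,dt .
\]
Hence each value $f(0)$ determines a unique regular solution. It is smooth, depends continuously on $f(0)$ and $\om$, and exists as long as it stays bounded.

We call a solution \emph{tame} if $s^\mu f(s)$ extends to a bounded holomorphic function on some half-plane $\Pi_S=\{\re s>S\}$. By Cauchy's estimates, a nonzero solution on $[0,\infty)$ which is regular and tame gives a profile satisfying \eqref{eq:symbol}. Our task is to find such a solution.

We need three other forms of \eqref{eq:f}. With $g=n/2-\alpha>0$, the function $P=e^{is/2}f$ solves
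\begin{equation}\label{eq:P}
sP''+nP'+\big(\tfrac s4-\om-ig+iW\big)P=0 .
\end{equation}
For regular solutions this yields the flux identity
\begin{equation}\label{eq:flux}
s^n\im(\bar PP')=\int_0^st^{n-1}(g-W)|P|^2\,dt .
\end{equation}
Where $f\neq0$, write $P'/P=a+iB$ with $a,B$ real. Up to a constant phase, \eqref{eq:f} is then equivalent to
\begin{equation}\label{eq:ric}
\alpha W'=aW,\quad
a'=-a^2-\frac nsa+B^2-\frac14+\frac\om s,\quad
B'=-2aB-\frac nsB+\frac{g-W}s .
\end{equation}
Finally, if $sf'/f=-\mu+\zeta/s$, then
\begin{equation}\label{eq:zeta}
\zeta'+i\zeta=\mu(n-1-\mu)-isW+\frac{(2\mu+2-n)\zeta}s-\frac{\zeta^2}{s^2}.
\end{equation}

Let $h$ be bounded and holomorphic on a domain which is invariant under upward translations. An integration by parts shows that
\[
\mathcal Th(s)=-i\int_0^\infty e^{-t}h(s+it)\,dt
\]
solves $(\mathcal Th)'+i\mathcal Th=h$. The operator $\mathcal T$ does not increase the supremum on any vertical line. On a half-plane $\Pi_S$ we also use the holomorphic function $h^*(s)=\overline{h(\bar s)}$.

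In both constructions, regular and tame solutions are matched by the following lemma. In it, $R$ will be the position of the front between the linear and the nonlinear region.

\begin{lemma}\label{lem:top}
Let $I$, $I'$ and $J=[r_-,r_+]$ be compact intervals. Let $F_0:I\times J\to\C$ be continuous, without zeros on the boundary, and with nonzero winding number along it. Let $R:I\times I'\to(-\infty,\infty]$ be continuous, with $R(\cdot,c)\le r_-$ for one endpoint $c$ of $I'$ and $R(\cdot,c)\ge r_+$ for the other. If $F:R^{-1}(J)\to\C$ is continuous and
\[
\sup_{R^{-1}(J)}|F(w,c)-F_0(w,R(w,c))|<\min_{\d(I\times J)}|F_0|,
\]
then $F$ has a zero.
\end{lemma}

\begin{proof}
Let $\tilde R=\max(r_-,\min(R,r_+))$. By Tietze's theorem, $F-F_0(w,R)$ extends to a continuous function $e$ on $I\times I'$ with the same bound. The map $(w,c)\mapsto(w,\tilde R)$ is linearly homotopic to an affine bijection onto $I\times J$, through maps sending boundary to boundary. So $F_0(w,\tilde R)+e$ has nonzero winding number along $\d(I\times I')$, and it vanishes somewhere. At such a point $r_-<\tilde R<r_+$, and therefore $F=0$.
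\end{proof}

\section{The case of high damping powers}\label{sec:power}

In this section we prove Theorem \ref{th:profile}(i). We fix $n>2$ and let $\alpha\to0$. Formally, the first equation in \eqref{eq:ric} then forces $W=0$ or $a=0$. The second alternative leads, for $s>4\om>0$, to the \emph{saturated state}
\begin{equation}\label{eq:sat}
B_*=\sqrt{\frac14-\frac\om s},\qquad
W_*=\frac n2-nB_*-sB_*'=\Big(\frac12-B_*\Big)\Big(n-\frac12-\frac1{4B_*}\Big).
\end{equation}
The last factor has a positive derivative in $s$. In terms of $b=B-B_*$, the last two equations in \eqref{eq:ric} read
\begin{equation}\label{eq:ab}
a'=-a^2-\frac nsa+(B+B_*)\,b,\qquad
b'=-2aB-\frac nsb+\frac{W_*-W-\alpha}s .
\end{equation}

\subsection{The linear cavity}
Setting $\alpha=W=0$ in \eqref{eq:f}, we find the regular solution $M_\om(s)={}_1F_1(i\om;n;-is)$, where ${}_1F_1$ is Kummer's function. Let $a_0(\om,s)$ and $B_0(\om,s)$ be the corresponding functions $a$ and $B$. By \eqref{eq:flux}, $M_\om$ has no zeros and $B_0>0$. Hence $a_0$ and $B_0$ are real-analytic. The linear solution fits the saturated state at the zeros of
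\[
F_0(\om,s)=a_0+i(B_0-B_*).
\]
The next lemma is the only place where $d>4$ is used in this section.

\begin{lemma}\label{lem:kummer}
There exist $\om_*>0$ and $s_*>4\om_*$ such that $W_*(\om_*,s_*)>0$ and such that $a_0(\om_*,\cdot)$ is nonnegative, with isolated zeros. Moreover, there are arbitrarily small rectangles around $(\om_*,s_*)$ on whose boundary $F_0$ does not vanish and has winding number $\pm1$.
\end{lemma}

\begin{proof}
\emph{Step 1: large $s$, and small $\om$.}
As $s\to+\infty$, locally uniformly in $\beta\in\C$, we have \cite[\S13.7]{DLMF}
\[
{}_1F_1(\beta;r;-is)=\frac{\Gamma(r)(is)^{-\beta}}{\Gamma(r-\beta)}
\Big(1+\frac{\beta(\beta-r+1)}{is}+O(s^{-2})\Big)+O(s^{\re\beta-r})
\]
for each $r>0$. We apply this to $M_\om$ and to $M_\om'=\frac\om n\,{}_1F_1(1+i\om;n+1;-is)$. It gives
\[
a_0/\om=(n-1)s^{-2}+O(s^{-3}+s^{-n}),
\]
uniformly for bounded $\om>0$. Since $n>2$, it follows that $a_0>0$ for large $s$, uniformly for such $\om$.

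The quotient $a_0/\om$ extends continuously to $\om=0$. There it equals $1/n$ at $s=0$, and for $s>0$ it equals
\[
s^{-n}\int_0^st^{n-1}\cos(s-t)\,dt=\frac{(n-1)(n-2)}{s^n}\int_0^st^{n-3}\big(1-\cos(s-t)\big)\,dt>0 .
\]
Thus $a_0>0$ on $[0,\infty)$ for small $\om>0$.

\emph{Step 2: for large $\om$, the function $a_0$ takes negative values.}
Suppose that $a_0\ge0$ on $[0,\infty)$ along a sequence $\om\to\infty$. Put $c=1/(12n)$ and $\hat s=(\om-nc)/(\frac14+c^2)$. We have $a_0(0)=\om/n>c$, and \eqref{eq:ric} gives $a_0'>0$ at any $s<\hat s$ where $a_0=c$. Hence $a_0\ge c$ on $[0,\hat s]$, and \eqref{eq:flux} yields $B_0(\hat s)\le n/(4c\hat s)=o(1)$. Also $B_0'\le n/(2s)$ everywhere. On the interval $1+c^2\le s/(4\om)\le1+2c^2$ we obtain
\[
B_0\le3nc^2+o(1)=\frac c4+o(1),\qquad \frac14-\frac\om s\ge\frac{c^2}5 ,
\]
so that $a_0'\le-a_0^2-c^2/9$. This inequality cannot hold on an interval longer than $3\pi/c$, a contradiction.

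\emph{Step 3: the first contact.}
Let $\om_*\in(0,\infty)$ be the infimum of those $\om>0$ for which $a_0$ takes a negative value. Then $a_0\ge0$ for $0<\om\le\om_*$. By Step 1 there are points $(\om_j,s_j)\to(\om_*,s_*)$ with $a_0(\om_j,s_j)<0$. Necessarily $s_*>0$ and $a_0=a_0'=0$ at $(\om_*,s_*)$. Since $B_0>0$, \eqref{eq:ric} shows that $s_*>4\om_*$ and $B_0=B_*$ at this point.

By \eqref{eq:ab} with $\alpha=W=0$, we have $a_0''=2B_*W_*/s$ there. If $W_*$ vanished at this point, we would get $a_0'''=2B_*W_*'/s>0$, which is incompatible with $a_0\ge0$. So $W_*>0$ and $a_0''>0$ at $(\om_*,s_*)$.

The local minimum value of $a_0(\om,\cdot)$ near $s_*$ is therefore analytic in $\om$. It is nonnegative for $\om\le\om_*$ and negative at $\om_j$. Hence it is positive just to the left of $\om_*$ and negative just to the right. Take a small interval $J$ around $s_*$, and then a small interval $I$ around $\om_*$. On $I\times J$ we have $a_0''>0$, and $a_0'$ has opposite signs at the two ends of $J$. So $a_0'$ vanishes at exactly two points of the boundary, it changes sign at each, and $a_0$ has opposite signs at these points. Thus $a_0+ia_0'$ has winding number $\pm1$. By \eqref{eq:ab}, the vector $(a_0,a_0')$ is the image of $(a_0,B_0-B_*)$ under a triangular matrix with positive diagonal. So $F_0$ has the same winding number.
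\end{proof}

We fix a compact neighborhood $I_0\subset(0,\infty)$ of $\om_*$ and a number $s_0<s_*$ such that $B_*$ and $W_*$ are defined and positive on $I_0\times[s_0,\infty)$. With $w_0=(n-1)\om$, we have on this set
\begin{equation}\label{eq:satinf}
B_*=\frac12-\frac\om s+O(s^{-2}),\qquad sW_*=w_0+O(s^{-1}),\qquad \frac{W_*'}{W_*}=-\frac1s+O(s^{-2}).
\end{equation}

\subsection{The far field}

\begin{lemma}\label{lem:far}
For each $\eps\in(0,1)$ there is $c_0>0$ with the following property. For small $\alpha$ and $S=\eps/\alpha$, there is a family of tame solutions $f_{\om,c}$ without zeros on $[S,\infty)$, continuous in $(\om,c)\in I_0\times[-c_0,c_0]$, such that at $s=S$
\[
|a|+|b|\le C_\eps\alpha^2,\qquad \Big|\log\frac W{W_*}\Big|\le2,\qquad
\pm\log\frac W{W_*}\ge\frac{c_0}2\quad\text{if }c=\pm c_0 .
\]
\end{lemma}

\begin{proof}
Put $\zeta=\eta-i\om^2$ and $sW=w_0e^\psi$. Equation \eqref{eq:zeta} and the relation $\alpha W'=aW$ become
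\begin{equation}\label{eq:eta}
\eta'+i\eta=-iw_0(e^\psi-1)+E(s,\eta),\qquad \alpha s^2\psi'=\re\eta .
\end{equation}
Here $E$ is holomorphic, and $E$ and $\d_\eta E$ are $O_\eps(\alpha)$ for $s\in\Pi_{S/2}$, $|\eta|\le1$. On $\Pi_{S/2}$ we solve
\[
\eta=\mathcal T\big[-iw_0(e^\psi-1)+E(s,\eta)\big],\qquad
\psi(s)=c-\frac1{2\alpha}\int_0^\infty\frac{(\eta+\eta^*)(s+t)}{(s+t)^2}\,dt
\]
for a holomorphic function $\eta$. We use the norm
\[
\|\eta\|=\sup_{\Pi_{S/2}}e^{-C_0/(\alpha\re s)}|\eta(s)|,\qquad C_0=1+4e\max_{I_0}w_0 .
\]
The operator $\mathcal T$ has norm at most $1$. The map $\eta\mapsto\psi-c$ has norm at most $1/C_0$, because $\int_r^\infty e^{C_0/(\alpha t)}\,dt/(\alpha t^2)\le e^{C_0/(\alpha r)}/C_0$.

On the ball $\|\eta\|\le\frac12e^{-2C_0/\eps}$ we have $|\eta|\le\frac12$, and $|\psi|\le1$ if $|c|\le\frac12$. On this ball the fixed point map has Lipschitz constant at most $\frac14+O_\eps(\alpha)$, and it sends $0$ to an element of norm $O(|c|)+O_\eps(\alpha)$. So it is a contraction of the ball if $|c|\le c_0(\eps)$ and $\alpha$ is small. The fixed point is continuous in $(\om,c)$, and $\psi$ is real on the real axis. The resulting solution $f$ is tame, since the logarithmic derivative of $s^\mu f$ is $\zeta/s^2$.

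For real $s\ge S$, Cauchy's estimate gives $\eta'=O_\eps(\alpha)$. Hence, by \eqref{eq:eta},
\[
\alpha s^2\psi'=-w_0(e^\psi-1)+O_\eps(\alpha),\qquad\psi(\infty)=c .
\]
For $c=\pm c_0$ this implies $\pm\psi\ge c_0$ on $[S,\infty)$. The assertions now follow from $f'/f=-\mu/s+O(s^{-2})$ and \eqref{eq:satinf}.
\end{proof}

\subsection{The saturated zone}
We now follow these solutions towards the origin. For small $\ell>0$, put $s_1=s_*-\ell$. Let $\Phi_{\om,R}$ be the flow, from $s_1$ to $R$, of the Riccati equation for $a+iB$ given by \eqref{eq:ric} with $\alpha=W=0$. It is a M\"obius transformation, and in particular injective.

\begin{lemma}\label{lem:slow}
One can fix $\eps$ so that the following holds for each small $\ell$ and all sufficiently small $\alpha$. There is a continuous function $R(\om,c)$ on $I_0\times[-c_0,c_0]$ with $R(\om,c_0)=s_0$ and $R(\om,-c_0)=S$. Whenever $|R-s_*|\le\ell/2$, the solution $f_{\om,c}$ extends without zeros to $[s_1,\infty)$, and, uniformly as $\alpha\to0$,
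\[
W(s_1)=o(\alpha),\qquad\Phi_{\om,R}\big((a+iB)(s_1)\big)=iB_*(\om,R)+o(1).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: diagonalization.}
In this step $s_0\le s\le S$, and constants are independent of $\eps$ and $\alpha$. Put
\[
\phi=\log(W/W_*),\qquad a_*=\alpha W_*'/W_*,\qquad\tilde a=a-a_*,\qquad\Omega=2B_* .
\]
By \eqref{eq:satinf}, $\Omega a_*+\alpha/s=O(\alpha/s^2)$. So \eqref{eq:ric} and \eqref{eq:ab} give $\alpha\phi'=\tilde a$ and
\begin{align*}
\tilde a'&=\Omega b+b^2-\tilde a^2-\big(2a_*+\tfrac ns\big)\tilde a+O(\alpha/s^2),\\
b'&=-\Omega\tilde a-\tfrac{W_*}s(e^\phi-1)-2\tilde ab-\big(2a_*+\tfrac ns\big)b+O(\alpha/s^2).
\end{align*}
Let $K=\Omega W_*/(\alpha s)\asymp1/(\alpha s^2)$, and define $\gamma,\Lambda>0$ and $\theta\in(0,1)$ by
\[
\gamma^3+\Omega^2\gamma=K,\qquad\Lambda^2=\gamma^2+\Omega^2,\qquad\theta=\gamma/\Lambda .
\]
The logarithmic derivatives of $\Omega$ and $K$ are $O(1/s)$, and hence so are those of $\gamma$, $\Lambda$ and $\theta$. From $\Lambda\asymp1+K^{1/3}$ and $\gamma=K/\Lambda^2$ we get
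\begin{equation}\label{eq:sizes}
\alpha\Lambda^3\lesssim\frac1s,\qquad\frac1{s\gamma}\lesssim\eps+\alpha^{1/3},\qquad\frac1{s^2\Lambda\gamma}\lesssim\alpha^{2/3}.
\end{equation}
As long as $|Z|\le1$, the vector $Z=\big(\phi,\ \tilde a/(\alpha\Lambda),\ \Omega b/(\alpha\Lambda^2)\big)$ satisfies
\[
Z'=\Lambda\begin{pmatrix}0&1&0\\0&0&1\\-\theta&\theta^2-1&0\end{pmatrix}Z
+O\Big(\frac{|Z|}s+(\gamma+\alpha\Lambda^3)|Z|^2+\frac1{s^2\Lambda}\Big).
\]
The matrix has eigenvalues $-\theta$, $\tau$ and $\bar\tau$, where $\tau=\theta/2+i\sqrt{1-\theta^2/4}$. They are distinct for all $\theta\in[0,1]$. Its left eigenvectors provide the coordinates
\[
y_1=Z_1-\theta Z_2+Z_3\in\R,\qquad y_2=-\theta\bar\tau Z_1+\tau Z_2+Z_3\in\C ,
\]
in which
\begin{equation}\label{eq:Zy}
Z=\frac{y_1}{1+2\theta^2}(1,-\theta,\theta^2)+O(|y_2|).
\end{equation}
Using \eqref{eq:sizes}, we arrive at
\begin{gather*}
y_1'=-\gamma y_1+\gamma e_1,\qquad y_2'=\Lambda\tau y_2+\gamma e_2,\qquad \re(\Lambda\tau)=\gamma/2,\\
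|e_1|+|e_2|\lesssim(\eps+\alpha^{1/3}+|y|)|y|+\alpha^{2/3}.
\end{gather*}

\emph{Step 2: the exit point.}
Fix $\kappa\in(0,1)$ so small that the error in \eqref{eq:Zy} is at most $|y_1|/20$ when $|y_2|\le\kappa|y_1|$. Next fix $\eps$, and then $\delta<c_0(\eps)/4$, so small that $|Z|\le1$ and $|e_1|+|e_2|\le\kappa\delta/4$ in the block
\[
|y_1|\le\delta,\qquad|y_2|\le\kappa\delta
\]
for all small $\alpha$. Then $|y_2|'>0$ on the face $|y_2|=\kappa\delta$, and $|y_1|'<0$ on the faces $y_1=\pm\delta$. As $s$ decreases, a solution can therefore leave the block only through $y_1=\pm\delta$, and it does so transversally.

At $s=S$ we have $\theta=o(1)$, and Lemma \ref{lem:far} gives $Z_2,Z_3=o(1)$. Thus $y_1=\phi+o(1)$ and $y_2=o(1)$ at this point, and $\pm y_1>\delta$ for $c=\pm c_0$. Let $R$ be the largest $s\in[s_0,S]$ with $|y_1(s)|\ge\delta$, provided that it exists and that $y_1$ is negative there. In all other cases put $R=s_0$. By transversality $R$ is continuous, and it has the stated values at $c=\pm c_0$.

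\emph{Step 3: beyond the exit point.}
Constants may now depend on $\delta$. Let $|R-s_*|\le\ell/2$. At $s=R$ we have $\Lambda\asymp\alpha^{-1/3}$ and $\theta=1+o(1)$. By \eqref{eq:Zy}, the numbers $-Z_1$, $Z_2$ and $-Z_3$ lie in $[\delta/4,\delta/2]$. Since $a_*=O(\alpha)$, this means that
\[
\phi(R)\le-\delta/4,\qquad a(R)\asymp\alpha^{2/3},\qquad-b(R)\asymp\alpha^{1/3}.
\]
We continue the solution from $R$ towards $s_1$ as long as $a(R)/2<a<1$ and $-1<b<0$. On this range $\alpha\phi'=a-a_*\gtrsim\alpha^{2/3}$, so that
\begin{equation}\label{eq:drop}
W(s)\le W_*(s)\exp\big(-\delta/4-c'\alpha^{-1/3}(R-s)\big)
\end{equation}
for some $c'>0$. In particular $a'$ and $b'$ are bounded, and $|a|+|b|\le C\ell+o(1)$. If $\ell$ is small, \eqref{eq:ab} and \eqref{eq:drop} then give $a'<0$ and $b'>0$. Hence $a\ge a(R)$ and $b\le b(R)$, and the continuation reaches $s_1$.

By \eqref{eq:drop}, $W(s_1)=o(\alpha)$ and $\int_{s_1}^RW=o(1)$. So the bounded function $a+iB$ solves the limiting Riccati equation up to an error which is $o(1)$ in $L^1(s_1,R)$. Its value at $R$ is $iB_*+o(1)$, and Gronwall's lemma completes the proof.
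\end{proof}

\subsection{Proof of Theorem \ref{th:profile}(i)}
Fix a small $\ell$ with $a_0(\om_*,s_1)>0$. By Lemma \ref{lem:kummer}, $|M_{\om_*}|$ is strictly increasing, and it has a positive derivative at $s_1$. So there is a closed ball $\mathcal U$ in $C^1([0,s_1])$, centered at $M_{\om_*}$, whose elements satisfy $\frac12\le|h|\le|h(s_1)|$. Choose a rectangle $I\times J$ as in Lemma \ref{lem:kummer}, with $I\subset I_0$ and $J\subset[s_*-\ell/2,s_*+\ell/2]$, such that $M_\om$ lies in the interior of $\mathcal U$ for $\om\in I$.

Let $\om\in I$ and $R(\om,c)\in J$, and put $W_1=|f_{\om,c}(s_1)|^{p-1}$. We solve
\[
sh''+(n+is)h'-\om h=-i\Big(\alpha+W_1\Big|\frac h{h(s_1)}\Big|^{p-1}\Big)h,\qquad h(0)=1,
\]
in $\mathcal U$. The operator on the left, acting on regular functions with $h(0)=0$, has a bounded inverse from $C^0$ to $C^1$. On $\mathcal U$, the size and the Lipschitz constant of the right hand side are $O(\alpha+pW_1)$, which tends to zero by Lemma \ref{lem:slow}. The contraction principle gives a solution $h=M_\om+o(1)$, continuous in $(\om,c)$. Then $f_{\om,c}(s_1)\,h/h(s_1)$ is a regular solution of \eqref{eq:f} which agrees with $f_{\om,c}$ at $s_1$. The derivatives agree exactly when
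\[
F(\om,c)=\Phi_{\om,R}\Big(\frac{h'}h(s_1)+\frac i2\Big)-\Phi_{\om,R}\Big(\frac{f_{\om,c}'}{f_{\om,c}}(s_1)+\frac i2\Big)
\]
vanishes. By Lemma \ref{lem:slow}, $F=F_0(\om,R)+o(1)$ uniformly. For small $\alpha$, Lemma \ref{lem:top} provides a zero of $F$, and hence a regular and tame solution. \qed

\section{The case of high dimensions}\label{sec:dim}

We now prove Theorem \ref{th:profile}(ii). Put $m=n/2$ and let $m\to\infty$. Except in Lemma \ref{lem:proper}, constants are independent of $m$ and $p$, and limits are uniform in $p\ge3$.

The function $\mathcal A(\xi)=\Ai(e^{-i\pi/3}\xi)$ solves $\mathcal A''+\xi\mathcal A=0$. Up to a factor, it is the only solution which decays upward along a vertical line. The first zero $-2.33\ldots$ of the Airy function $\Ai$ gives a simple zero
\[
R_0-iG_0=-2.33\ldots\times e^{i\pi/3}
\]
of $\mathcal A$. Zeros of this type describe the scattering resonances of a ball at large angular momentum \cite{Ol}, and this suggests the scaling below. We fix a rectangle $I\times J\subset[1,3]\times[-2,0]$ around $(G_0,R_0)$ in which $\mathcal A(R-iG)$ has no other zero.

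For $G\in I$ we set
\[
\eps=Gm^{-2/3},\qquad\om=-m/\eps,\qquad s=m\eps z,\qquad z=1+m^{-2/3}\xi .
\]
Let $L\ge10$ be a large constant, to be fixed in Lemma \ref{lem:out}. Put $z_1=1+Lm^{-2/3}$ and $z_2=m^{7/3}$, and let $s_1,s_2$ be the corresponding values of $s$. By \eqref{eq:P}, the function $Y=(z/z_1)^mP$ solves
\[
Y_{zz}+\Big(m^2q+\frac{im\eps W}z\Big)Y=0,\qquad
q(z)=\frac{\eps^2}4+\frac{1-i\eps g/m}z-\frac{1-1/m}{z^2}.
\]
In the variable $\xi$ this reads
\begin{equation}\label{eq:Y}
Y_{\xi\xi}+(m^{2/3}q+i\mathcal W)Y=0,\qquad\mathcal W=\frac{G|P|^{p-1}}{mz},\qquad m^{2/3}q=\xi-iG+o(1),
\end{equation}
where the last relation holds locally uniformly in $\xi\in\C$.

\subsection{The outgoing solution}

\begin{lemma}\label{lem:out}
If $L$ is large enough, then for large $m$, $G\in I$ and $0<\rho\le e^{-m^{1/3}}$ there is a tame solution on $[s_1,\infty)$, continuous in $(G,\rho)$, with
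\[
|f(s_1)|=\rho,\qquad\frac{Y_\xi}Y\Big|_{\xi=L}=\frac{\mathcal A'(L-iG)}{\mathcal A(L-iG)}+o(1).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the linear solution.}
We have $|\mu|\asymp m^{5/3}$ and $s_2=Gm^{8/3}$. Consider \eqref{eq:zeta} with $W=0$ on the part of $\Pi_0$ where $\max(\re s,\im s)>\frac12m^{8/3}$. After applying $\mathcal T$ it is a contraction on the ball $\sup|\zeta|\le2|\mu|^2$. We obtain a solution $f_0\not\equiv0$ of the linear equation, and it extends holomorphically to $\Pi_0$. Let $Y_0$ be the corresponding function $Y$. Since $|\mu|^2/s_2\lesssim m^{2/3}$, we have for $\re s\ge s_2$ and $t\ge0$
\begin{equation}\label{eq:half}
|f_0f_0^*(s)|\le e^{Cm^{2/3}}\Big(\frac{s_2}{|s|}\Big)^{2\alpha}|f_0(s_2)|^2,\qquad
|Y_0(s+it)|^2\le e^{-t/2}|Y_0(s)|^2 .
\end{equation}

We claim that in the quadrant $\re z\ge z_1$, $\im z\ge0$,
\begin{equation}\label{eq:wkb}
r:=\frac{\d_zY_0}{Y_0}-im\sqrt q\qquad\text{satisfies}\qquad|r|\le\frac{C_1}{|z-1|}.
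\end{equation}
In this quadrant $\re(zq)\ge1-1/z_1\ge\eps$ and $\im(zq)\ge-\eps$. Hence $|\arg q|\le3\pi/4$, and the principal root satisfies $\re\sqrt q\ge\frac13|q|^{1/2}$. Moreover $q=\eps^2(z-z_+)(z-z_-)/(4z^2)$, where $z_+=1+i\eps+O(1/m)$ and $z_-=-4\eps^{-2}(1+O(\eps))$. With constants independent of $L$, this gives
\[
\Big|\frac{\d_zq}q\Big|\lesssim\frac1{|z-1|},\qquad
m|q|^{1/2}|z-1|\gtrsim\frac{m|z-1|^{3/2}}{|z|}\gtrsim L^{3/2}.
\]
On a vertical line, parametrized by $t=\im z$, we have $\d_tr=2m\sqrt q\,r+m\,\d_z\sqrt q-ir^2$. At a point where $|r|=C_1/|z-1|$ it follows that
\[
\d_t|r|\ge\frac{m|q|^{1/2}}{|z-1|}\Big(\frac23C_1-C-CC_1^2L^{-3/2}\Big)>0,
\]
if first $C_1$ and then $L$ are chosen large. For fixed $m$ and $t\to\infty$, both $\d_zY_0/Y_0$ and $im\sqrt q$ equal $im\eps/2+(g+im/\eps)/z+O(|z|^{-2})$. So \eqref{eq:wkb} holds strictly for large $t$. As $C_1/|z-1|$ decreases in $t$, it propagates down to $t=0$. This proves the claim, and shows that $Y_0$ has no zeros in the quadrant.

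We normalize $Y_0=1$ at $z_1$, so that $|f_0(s_1)|=1$. By \eqref{eq:Y} and \eqref{eq:wkb}, as $m\to\infty$ the functions $Y_0$ are precompact on bounded sets of $\xi\in\C$. Every limit solves the Airy equation and decays upward along $\re\xi=L$. Therefore
\begin{equation}\label{eq:airy}
Y_0=\mathcal A(\xi-iG)/\mathcal A(L-iG)+o(1)\qquad\text{locally uniformly in }\xi\in\C .
\end{equation}

For real $z\ge z_1$ we have $|\im q|\le\eps/z$ and $\re q\ge\eps^2/4+(z-1)/z^2$. Thus
\[
0\le-\im\sqrt q\le\frac{|\im q|}{2\sqrt{\re q}}\le\frac1z\min\Big(1,\frac{\eps z}{2\sqrt{z-1}}\Big).
\]
The minimum is $o(1)$ on $[z_1,m^{5/4}]$, and $\log(z/m^{5/4})\le\frac{13}{28}\log z$ for $z\le z_2$. Integrating \eqref{eq:wkb}, we get $m^{-C}\le|Y_0|\le m^C(z/z_1)^{0.47m}$ on $[z_1,z_2]$. Since $|f_0|=(z/z_1)^{-m}|Y_0|$, we conclude that
\begin{equation}\label{eq:real}
|Y_0|\ge m^{-C},\qquad|f_0|\,(1+|Y_0|)\le m^C(z/z_1)^{-0.06m}\qquad\text{on }[z_1,z_2].
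\end{equation}

\emph{Step 2: the nonlinear correction.}
We return to the variable $s$ and put $f=\rho f_0\psi$. The equation becomes $(Y_0^2\psi')'=-is^{-1}Y_0^2W\psi$. We solve it in the form
\[
\psi(s_1)=1,\qquad\psi'(s)=\frac i{Y_0(s)^2}\int_s^{i\infty}Y_0^2\,W\psi\,\frac{dt}t,\qquad
W=(\rho^2f_0f_0^*\psi\psi^*)^{(p-1)/2}.
\]
Here $\psi$ is continuous on $[s_1,s_2]\cup\overline{\Pi_{s_2}}$, holomorphic in $\Pi_{s_2}$, and $\sup|\psi-1|\le1$. The path of integration is vertical if $\re s\ge s_2$. Otherwise it runs along the real axis to $s_2$ and then vertically.

By \eqref{eq:half}, $|W|\le\beta^{p-1}s_2/|s|$ in the half-plane, where $\beta=2\rho e^{Cm^{2/3}}|f_0(s_2)|$. By \eqref{eq:real}, $\beta(1+|Y_0(s_2)|)\le\rho$. On the segment we have $|W|\le(2\rho|f_0|)^{p-1}$ and $2\rho|f_0|\le\frac12$. Using \eqref{eq:half} and \eqref{eq:real} again, the right hand side of the equation for $\psi'$ is bounded by
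\[
C\rho^2s_2|s|^{-2}\quad\text{in the half-plane},\qquad m^C\rho^2\quad\text{on the segment}.
\]
Since $p\,t^{p-1}\le3t^2$ for $0\le t\le\frac12$, the same bounds hold for its Lipschitz constant with respect to $\psi$. After integration we have a contraction, with constant $m^C\rho^2=o(1)$. In the variable $z$ its domain does not depend on $G$, and the fixed point is continuous in $(G,\rho)$. The solution $f$ is tame because $\psi$ is bounded. Finally $\psi'(s_1)=o(1)$, and \eqref{eq:airy} gives the assertion.
\end{proof}

\subsection{The absorbing core}
Let $P$ be the regular solution with $P(0)=A>0$. If it exists on $[0,s_1]$, put
\[
N(G,A)=\big(|Y|^2+|Y_\xi|^2\big)^{1/2}\big|_{\xi=L}>0,
\]
and otherwise put $N=\infty$. The position of the front will be $R=L+m^{-1/3}\log N$.

\begin{lemma}\label{lem:proper}
For fixed $m$ and $p$, the function $R:I\times(0,\infty)\to(-\infty,\infty]$ is continuous. Uniformly in $G$, it tends to $-\infty$ as $A\to0$ and to $+\infty$ as $A\to\infty$.
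\end{lemma}

\begin{proof}
In view of continuous dependence, it suffices to show that a bound on $N$ implies a bound on $\sup_{[0,s_1]}|P|$. Define the mean value $\Theta(s)>0$ by
\[
\Theta^{p+1}=ns^{-n}\int_0^st^{n-1}|P|^{p+1}\,dt .
\]
Integrating \eqref{eq:P}, and using \eqref{eq:flux} and H\"older's inequality, we find
\[
n|P'|\le\Theta^p+C\Theta,\qquad n|P||P'|\ge\Theta^{p+1}-g\Theta^2 .
\]
The second inequality bounds $\Theta(s_1)$ in terms of $N$. Together they give $|P|\ge\Theta(1-C\Theta^{1-p})$, and so $|P|^{p+1}\ge\Theta^{p+1}-C\Theta^2$ by Bernoulli's inequality. Consequently
\[
s(\Theta^{p+1})'=n\big(|P|^{p+1}-\Theta^{p+1}\big)\ge-C\Theta^2,
\]
that is, $s(\Theta^{p-1})'\ge-C$. It follows that $\Theta^{p-1}\le C(1+\log(s_1/s))$. Hence $|P'|\le C(1+\log(s_1/s))^{p/(p-1)}$, which is integrable on $(0,s_1)$.
\end{proof}

We next show that the core imposes a Dirichlet condition at $\xi=R$. For $(G,R)\in I\times J$, let $D$ solve
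\[
D''+(\xi-iG)D=0,\qquad D(R)=0,\qquad D'(R)=1 .
\]
Since $\im(\bar DD')(L)=G\int_R^L|D|^2>0$, we have $D(L)\neq0$.

\begin{lemma}\label{lem:dirichlet}
Uniformly over all $(G,A)$ with $R(G,A)\in J$, the regular solution satisfies
\[
\frac{Y_\xi}Y\Big|_{\xi=L}=\frac{D'(L)}{D(L)}+o(1).
\]
\end{lemma}

\begin{proof}
Take any sequence of parameters with $m\to\infty$ and $R\in J$; the power $p$ may vary along it. After extraction, $G$, $R$ and the Cauchy data of $\hat Y=Y/N$ at $\xi=L$ converge. We denote the first two limits again by $G$ and $R$. Let $Y_\infty\not\equiv0$ solve $Y_\infty''+(\xi-iG)Y_\infty=0$ with the limiting data. We have to show that $Y_\infty(R)=0$. By the definition of $R$,
\begin{equation}\label{eq:weight}
|P|=\exp\big(m^{1/3}(R-\xi+o(1))\big)\,|\hat Y|\qquad\text{on }[R-1,L].
\end{equation}
For each $\eta>0$, a continuity argument in \eqref{eq:Y} therefore gives $\mathcal W\to0$ uniformly on $[R+\eta,L]$, and $\hat Y\to Y_\infty$ in $C^1([R+\eta,L])$.

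Suppose that $Y_\infty(R)\neq0$, and choose $K>0$ with
\[
\im(\bar Y_\infty Y_\infty')(R)+K|Y_\infty(R)|^2\ge1 .
\]
Consider the interval of those $\xi\in[R-1,L]$ for which $\int_\xi^L\mathcal W\le K+1$. By Gronwall's lemma, $\hat Y$ and $\hat Y_\xi$ are uniformly bounded on it. So $|\hat Y|\ge|Y_\infty(R)|/2$ on its intersection with a fixed neighborhood of $R$. If the interval contained $[R-2\eta,R-\eta]$ along a subsequence, with $\eta$ small, then \eqref{eq:weight} would give $\mathcal W\to\infty$ uniformly there, which is impossible. Hence $\int_\xi^L\mathcal W$ attains the values $K$ and $K+1$ at points tending to $R$. Between these points there is $\xi_m$ with $\mathcal W(\xi_m)\to\infty$.

By \eqref{eq:Y}, $\d_\xi\im(\overline{\hat Y}\hat Y_\xi)=(G+o(1)-\mathcal W)|\hat Y|^2$. We integrate over $[\xi_m,L]$. The measure $\mathcal W\,d\xi$ on this interval has mass between $K$ and $K+1$ and concentrates at $R$, so
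\[
\im(\overline{\hat Y}\hat Y_\xi)(\xi_m)\ge1-o(1).
\]
On the other hand, $W\ge m>g$ at the point $s$ corresponding to $\xi_m$. The integrand in \eqref{eq:flux} is thus positive only where $|P(t)|<|P(s)|$, and it follows that $\im(P'/P)(s)\le g/n\le\frac12$. As $ds/d\xi=Gm^{-1/3}$, we obtain $\im(\overline{\hat Y}\hat Y_\xi)(\xi_m)\le o(1)$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th:profile}(ii)}
Let $m$ be large. If $R(G,A)\in J$, then $\rho=|P(s_1)|$ satisfies $0<\rho\le N\le e^{-m^{1/3}}$. Let $F(G,A)$ be the value of $Y_\xi/Y$ at $\xi=L$ for the regular solution, minus its value for the solution of Lemma \ref{lem:out} with this $\rho$. Since the Wronskian of $D$ and $\mathcal A(\cdot-iG)$ is constant, Lemmas \ref{lem:out} and \ref{lem:dirichlet} give
\[
F(G,A)=\frac{\mathcal A(R-iG)}{D(L)\,\mathcal A(L-iG)}+o(1).
\]
The denominator is continuous and has no zeros on $I\times J$. The main term therefore has winding number $\pm1$ along the boundary. By Lemmas \ref{lem:proper} and \ref{lem:top}, $F$ has a zero as soon as $m$ exceeds a bound independent of $p$. At this zero the two solutions have the same modulus and the same logarithmic derivative at $s_1$. After a constant rotation of the phase they join to a regular and tame solution. \qed

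\section{Proofs for blow-up of localized solutions and for low dimensions}\label{sec:cauchy}

\subsection{The linearized flow}
Let $u_*$ be given by Theorem \ref{th:profile}, and fix an integer $k>d/2$. Let $\X$ be the space of continuous radial functions $v$ which vanish at infinity and satisfy $\nabla^kv\in L^2$, with the norm
\[
\|v\|_\X=\|v\|_{L^\infty}+\|\nabla^kv\|_{L^2}.
\]
By the Gagliardo-Nirenberg inequality, $\|\nabla^lv\|_{L^{2k/l}}\lesssim\|v\|_\X$ for $0\le l\le k$. Hence $\X$ is an algebra, and cutting off and mollifying shows that $C_c^\infty\cap\X$ is dense in it. By \eqref{eq:symbol}, $Q\in\X$. Splitting $v$ smoothly at frequency $N\ge1$ gives
\begin{equation}\label{eq:free}
\|e^{it\Delta/2}v\|_{L^\infty}\le C_N\|v\|_{L^\infty}+CN^{d/2-k}\|\nabla^kv\|_{L^2},\qquad|t|\le1 .
\end{equation}
So $e^{it\Delta/2}$ is a strongly continuous group on $\X$. Schr\"odinger equations with a polynomial nonlinearity are therefore locally well-posed in $\X$, with smooth dependence on the data and on the coefficients.

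Put $\mathcal Dv(y)=4^{-\mu}v(y/2)$. Then $\|\mathcal D\|\le4^{-\alpha}$ on $\X$, and $\mathcal Du_*(-\frac14)=u_*(-1)=Q$. The linearization of \eqref{eq:pure} at $u_*$ is
\begin{equation}\label{eq:lin}
\d_tv=\tfrac i2\Delta v-\mathcal Mv,\qquad
\mathcal Mv=|u_*|^{p-1}v+(p-1)|u_*|^{p-3}\re(\bar u_*v)\,u_* .
\end{equation}
Let $\mathcal L$ be the bounded real-linear operator $v(-1)\mapsto\mathcal Dv(-\frac14)$. Its spectrum is understood to be that of its complexification.

\begin{lemma}\label{lem:ess}
Outside the closed disc of radius $4^{-\alpha}$, the spectrum of $\mathcal L$ consists of isolated eigenvalues of finite algebraic multiplicity.
\end{lemma}

\begin{proof}
By self-similarity, $\mathcal L^jv(-1)=\mathcal D^jv(-4^{-j})$. Fix $j$, and take a sequence of solutions $v_l$ of \eqref{eq:lin} on $[-1,-4^{-j}]$ with data in the unit ball of $\X$. They are bounded in $\X$, and their time derivatives are bounded in $H^{k-2}_{\rm loc}$. After extraction they converge in $H^{k-1}_{\rm loc}\cap L^\infty_{\rm loc}$, uniformly in time. Put $v=v_l-v_{l'}$ and let $l,l'\to\infty$.

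By \eqref{eq:symbol}, the derivatives of order $r$ of the coefficients of $\mathcal M$ are $O((1+|x|)^{-2-r})$. They thus have uniformly small tails in $L^{2k/r}$. H\"older's inequality outside a large ball, and local convergence inside it, give
\[
\|\mathcal Mv\|_{L^\infty}+\big\|[\nabla^k,\mathcal M]v\big\|_{L^2}\to0\qquad\text{uniformly in time}.
\]
We have $\re(\bar h\,\mathcal Mh)\ge0$ pointwise for every $h$. The energy estimate therefore yields $\|\nabla^kv(t)\|_{L^2}\le2+o(1)$. Since $\mathcal Mv$ is bounded in $\X$, \eqref{eq:free} with large $N$ shows that the Duhamel term tends to zero in $L^\infty$. So $\|v(t)\|_{L^\infty}\le C+o(1)$, with $C$ independent of $j$. Altogether,
\[
\limsup_{l,l'\to\infty}\big\|\mathcal L^j\big(v_l(-1)-v_{l'}(-1)\big)\big\|_\X\le C4^{-\alpha j}.
\]
The image of the unit ball under $\mathcal L^j$ is thus covered by finitely many balls of radius $2C4^{-\alpha j}$. By Nussbaum's theorem \cite{Nu}, the essential spectral radius is the limit of the $j$-th roots of the infima of such radii, and the spectrum beyond it consists of isolated eigenvalues of finite algebraic multiplicity.
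\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Only finitely many pairs with $d\ge5$ are left out by Theorem \ref{th:profile}. We also discard $(5,3)$, $(5,5)$ and $(6,3)$, so that $s_c>2$. Multiplying $u$ by $\sigma^\alpha$ and changing $\lambda$, we may assume $\sigma=1$. We place the blow-up time at $t=0$.

If $\nu>0$, we remove the potential by the lens transform \cite{Car1},
\begin{equation}\label{eq:lens}
u(t,x)=(\cos\nu t)^{-d/2}e^{-\frac i2\nu|x|^2\tan\nu t}\,w\Big(\frac{\tan\nu t}\nu,\frac x{\cos\nu t}\Big).
\end{equation}
If $\nu=0$, we put $w=u$. With $b_r(t)=(1+\nu^2t^2)^{d(r-1)/4-1}$, the equation becomes
\[
i\d_tw+\tfrac12\Delta w=\lambda b_3(t)|w|^2w-ib_p(t)|w|^{p-1}w .
\]
Let $w_j(t,y)=4^{-j\mu}w(4^{-j}t,2^{-j}y)$ for $-1\le t\le-\frac14$. It solves the same equation with the coefficients $\lambda4^{-j(1-2\alpha)}b_3(4^{-j}t)$ and $b_p(4^{-j}t)$. These differ from $0$ and $1$ by $O(2^{-j})$, because $\lambda=0$ unless $\alpha\le\frac14$. Moreover $w_{j+1}(-1)=\mathcal Dw_j(-\frac14)$. For large $j$ and small $v_j=w_j(-1)-Q$, the evolution thus takes the form
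\begin{equation}\label{eq:rec}
v_{j+1}=\mathcal Lv_j+\mathcal N_j(v_j).
\end{equation}
Here $\|\mathcal N_j(0)\|_\X\le C2^{-j}$, and $\mathcal N_j$ has Lipschitz constant at most $C(r+2^{-j})$ on the ball of small radius $r$.

By Lemma \ref{lem:ess} we can choose $\vartheta\in(4^{-\alpha},1)$ such that $\mathcal L$ has no spectrum of modulus $\vartheta$. Note that $\vartheta>\frac12$. Let $\pi_+$ and $\pi_-$ be the real spectral projections for the spectrum outside and inside this circle. The range of $\pi_+$ has finite dimension. By density, there is a linear map $E$ from this range into $C_c^\infty\cap\X$ with $\pi_+E=\mathrm{id}$. Choose $Q_0\in C_c^\infty\cap\X$ close to $Q$, and a large $j_0$. We look for a sequence $(v_j)_{j\ge j_0}$ such that
\begin{align*}
\pi_+v_j&=-\sum_{l\ge j}\mathcal L^{j-l-1}\pi_+\mathcal N_l(v_l),\\
\pi_-v_j&=\mathcal L^{j-j_0}\pi_-(Q_0-Q+Eh)+\sum_{j_0\le l<j}\mathcal L^{j-l-1}\pi_-\mathcal N_l(v_l),
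\end{align*}
where
\[
h=-\pi_+(Q_0-Q)-\sum_{l\ge j_0}\mathcal L^{j_0-l-1}\pi_+\mathcal N_l(v_l).
\]
By the choice of $\vartheta$, the sums define bounded operators for the norm $\sup_j\vartheta^{j_0-j}\|v_j\|_\X$. The system is a contraction on the ball of radius $r$ in this norm, provided that first $r$, and then $\|Q_0-Q\|_\X$ and $2^{-j_0}$, are small. Its solution satisfies \eqref{eq:rec}, tends to zero, and has
\[
w_{j_0}(-1)=Q+v_{j_0}=Q_0+Eh\in C_c^\infty(\R^d).
\]

We have constructed a solution $w\in C([-4^{-j_0},0);\X)$ with datum in $C_c^\infty$. By uniqueness and persistence of regularity it stays in $\mathcal S(\R^d)$. By continuous dependence, $w_j\to u_*$ in $C([-1,-\frac14];\X)$, which means that $(-t)^\mu w(t,\sqrt{-t}\,\cdot)\to Q$ in $\X$. As $Q$ is continuous and vanishes at infinity, \eqref{eq:lens} gives the same limit for $u$ in $L^\infty$.

Finally, let $j_0\to\infty$ with $Q_0$ fixed. Then $Q_0+Eh$ stays bounded in a finite-dimensional subspace of $C_c^\infty$. The datum of $u$ therefore has $H^2$ norm $O(2^{-j_0(s_c-2)})$. A translation in time completes the proof. \qed

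\subsection{Proof of Proposition \ref{prop:low}}
Let $H=-\frac12\Delta+V$. The mass is non-increasing. Differentiating \eqref{eq:NLS} in time, we find
\[
\frac12\frac d{dt}\|\d_tu\|_{L^2}^2\le\int_{\R^d}\big(|\lambda||u|^2-\sigma|u|^{p-1}\big)|\d_tu|^2\,dx\le C\|\d_tu\|_{L^2}^2 .
\]
Write the equation as $Hu=h+i\sigma|u|^{p-1}u$, where $h=i\d_tu-\lambda|u|^2u$. An integration by parts shows that
\[
Z=\int_{\R^d}|u|^{p-1}\bar u\,Hu\,dx=\int_{\R^d}|u|^{p-1}\bar u\,h\,dx+i\sigma\|u\|_{L^{2p}}^{2p}
\]
satisfies $|\im Z|\le(p-1)\re Z$. Hence $\sigma\|u\|_{L^{2p}}^p\le p\|h\|_{L^2}$. The cubic term in $h$ is absorbed by means of $|\lambda||u|^3\le\frac\sigma{2p}|u|^p+C|u|$. It follows that $\|Hu\|_{L^2}\le Ce^{Ct}$, and this gives the $H^2$ bound.

Suppose that $T<\infty$. If $d\le3$, then $u$ is bounded, contrary to \eqref{eq:alt}. If $d=4$, then $u$ is bounded in $L^r$ for every $2\le r<\infty$. The time derivative of the nonlinearity is then bounded in $L^{3/2}$. The pair $(3,3)$ is admissible, and so is $(p,r)$ with $r=2p/(p-1)$. The local in time Strichartz estimates for $e^{-itH}$ \cite{Car2} give $\d_tu\in L^p(0,T;L^r)$, and thus $(1+H)u\in L^p(0,T;L^r)$. As $V\ge0$, the kernel of $(1+H)^{-1}$ is dominated by that of $(1-\frac12\Delta)^{-1}$. The latter maps $L^r(\R^4)$ to $L^\infty$, because $r>2$. So $u\in L^p(0,T;L^\infty)$, which again contradicts \eqref{eq:alt}. \qed

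\end{document}
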